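\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sP}{\mathsf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\SAT}{SAT}
\allowdisplaybreaks[1]
\title[Parisi measure and optimization of random Max-3-SAT]{Parisi measure and optimization of random Max-3-SAT at large clause density}
\author{Claude}
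\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a local algorithm, run on a random 3-SAT formula with $n$ variables and $\alpha n$ clauses, satisfies the optimal number of clauses up to an error $o(\sqrt\alpha)\,n$ as $\alpha\to\infty$. The advantage of the optimum over a random assignment has order $\sqrt\alpha\,n$ and is given by a mixed Ising spin glass. We show that the Parisi measure of this spin glass has connected support at every temperature. When it is not a point mass, it consists of a smooth positive density and an atom at each endpoint. The proof combines a quantitative inequality for moments of derivatives of the Parisi PDE with a continuity argument in the temperature.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A random assignment satisfies about $7/8$ of the clauses of a 3-SAT formula, and in the worst case it is NP-hard to guarantee a better approximation ratio \cite{Hastad}. For a random formula with $n$ variables and $\alpha n$ clauses, the best assignment gains an additional amount of order $\sqrt\alpha\,n$ when $\alpha$ is large \cite{CGHS}. A basic question is whether an efficient algorithm can collect all of this gain. The answer is expected to depend on whether the overlaps between near-optimal assignments fill an interval or leave a gap.

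The size of the gain is known. Leuzzi and Parisi \cite{LP} predicted that it is the ground state energy of a mixed spin glass with one-, two- and three-spin interactions. Panchenko \cite{PanchenkoSAT} proved this, following the work of Dembo, Montanari, and Sen on extremal cuts \cite{DMS}. That energy is determined by the Parisi formula \cite{Talagrand,Panchenko}, whose minimizer is unique \cite{ACunique}. Crisanti, Leuzzi, and Parisi \cite{CLP} solved the 3-SAT variational problem numerically with a continuous order parameter, that is, with full replica symmetry breaking.

The algorithmic role of this property was discovered by Subag \cite{Subag} for spherical models and by Montanari \cite{Montanari} for the Sherrington--Kirkpatrick (SK) model. Montanari's algorithm was extended to mixed models by El Alaoui, Montanari, and Sellke \cite{AMS} and to external fields by Sellke \cite{Sellke}. Sparse versions were developed for Max-Cut in \cite{AMScut} and for other constraint satisfaction problems in \cite{CHM}. The Ising algorithms are shown to reach the optimum under the hypothesis that the Parisi measure has no gap. This hypothesis is not a formality: local algorithms are strictly suboptimal for cuts in $k$-uniform hypergraphs with even $k\ge4$ \cite{CGPR}, and such obstructions pass from spin glasses to the associated sparse problems \cite{JMSS}.

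For the SK model, gaps have now been excluded. Lopatto proved that the support is an interval at every temperature, first at zero field \cite{L1} and then at positive field \cite{L2}. The zero-field case at zero temperature is treated in \cite{HBChen,OAI}. For pure $p$-spin models with $p\ge3$, Zhou \cite{Zhou} showed that below the Gardner temperature the support consists of the origin and a separate interval, so a gap is present. General mixtures can have any finite depth of symmetry breaking \cite{AL}, and the de Almeida--Thouless criterion can fail for them \cite{MS}. None of these results decides the 3-SAT mixture, which is not a small perturbation of the SK model.

We show that the Parisi measure of the 3-SAT mixture has connected support at every temperature. We deduce, with no unproved hypothesis, that random Max-3-SAT at large density can be optimized by a local algorithm.

\subsection{Main results}

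Consider $\lfloor\alpha n\rfloor$ independent clauses, each the disjunction of three independent uniform literals on $n$ variables. Let $\SAT(\sigma)$ be the number of clauses satisfied by $\sigma\in\{-1,1\}^n$. Put
\[
 \xi(q)=\frac{(1+q)^3-1}3,
\]
and let $H_n$ be the centered Gaussian process on $\{-1,1\}^n$ with covariance $n\xi(\sigma\cdot\sigma'/n)$. The limit $P_*=\lim_n n^{-1}\E\max H_n$ exists by the Parisi formula. Panchenko's theorem \cite{PanchenkoSAT} gives
\begin{equation}\label{eq:opt}
 \limsup_{n\to\infty}\Bigl|\frac1n\E\max_\sigma\SAT(\sigma)-\frac{7\alpha}8-\frac{\sqrt{3\alpha}}8P_*\Bigr|=o(\sqrt\alpha)
 \qquad(\alpha\to\infty).
\end{equation}
A \emph{local algorithm} attaches independent random labels to the variables and computes each $\sigma_i$ from the labeled neighborhood of $i$, of a fixed radius, in the signed factor graph.

\begin{theorem}\label{thm:alg}
For every $\varepsilon>0$ there is $\alpha_0$ such that, for each $\alpha\ge\alpha_0$, some local algorithm outputs $\widehat\sigma$ with
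\[
 \SAT(\widehat\sigma)\ge\max_\sigma\SAT(\sigma)-\varepsilon\sqrt\alpha\,n
\]
with probability tending to one as $n\to\infty$. The radius depends only on $\varepsilon$. The algorithm uses $O_\varepsilon(\alpha n)$ arithmetic operations and evaluations of fixed functions that depend only on $\varepsilon$.
\end{theorem}

Let $\nu_\beta$ be the Parisi measure of $\beta H_n$, that is, the minimizer of \eqref{eq:functional} below. Throughout, $Z$ is a standard Gaussian variable.

\begin{theorem}\label{thm:main}
For every $\beta>0$ there are $0<q_-\le q_+<1$ with $\supp\nu_\beta=[q_-,q_+]$. If $q_-<q_+$, then
\[
 \nu_\beta=a_-\delta_{q_-}+f(q)\mathbf 1_{(q_-,q_+)}\dd q+a_+\delta_{q_+},\qquad a_->0,\quad a_+\ge\frac15,
\]
where $f$ is smooth and strictly positive on $[q_-,q_+]$. Moreover, $\nu_\beta=\delta_q$ if and only if
\begin{equation}\label{eq:AT}
 q=\E\tanh^2(\beta(1+q)Z),\qquad 2\beta^2(1+q)\,\E\sech^4(\beta(1+q)Z)\le1.
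\end{equation}
In particular, $q_-<q_+$ for all sufficiently large $\beta$.
\end{theorem}

The proofs are completed in Sections~\ref{sec:structure} and~\ref{sec:alg}. We make no claim about $k$-SAT with $k\ge4$, or about exact optimality at a fixed $\alpha$.

\subsection{Ideas of the proof}

We follow the strategy of \cite{L1,L2}: a gap forces one sign on a moment of derivatives of the Parisi PDE, while shape inequalities for the PDE force the other. For the SK model this moment only has to be positive. Here it must exceed an explicit positive quantity, and the inequality is false without further information.

\smallskip
\emph{Step 1: Reduce a gap to a second-derivative inequality.}
Let $Q(t)$ be the variance of the magnetization martingale and $S=Q'$. In a gap, $\sqrt t\,S(t)$ has an interior maximum, at which
\[
 2tS\ge1+Q,\qquad S'=-\frac S{2t},\qquad S''\le\frac{3S}{4t^2}.
\]
We show that the first two relations contradict the third.

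\smallskip
\emph{Step 2: Bound the Gaussian parameter.}
We use the spatial scale $\lambda$ and the parameter $d=1/(\lambda^2t)$ of \cite{L2}. As there, a comparison with a Gaussian profile turns the first relation into a parameter bound, in our case $d<2/3$.

\smallskip
\emph{Step 3: Prove a quantitative covariance inequality.}
An identity from \cite{L1} expresses $S''$ through two nonnegative covariances. We bound their sum from below by products of first moments. The bound improves with a parameter $\gamma$ that measures the convexity of the potential of the diffusion.

\smallskip
\emph{Step 4: Propagate convexity along the support.}
The general bound on $\gamma$ is too weak when $d$ is near $2/3$. However, the mass of the Parisi measure adds convexity to the potential, and a maximum principle bounds the rate at which this gain is lost. If the support is an interval, then $d<2/3$ already at its left endpoint, and $d$ decreases quickly afterwards. Thus either $d$ is small or $\gamma$ is large. The inequality is therefore strict whenever the support is connected, and continuity in $\beta$ shows that a gap never opens.

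\smallskip
\emph{Step 5: Realize the martingale on the formula.}
Connected support gives exactly the variance inequality needed to generate the magnetization martingale by message passing. We work at a large finite $\beta$ and do not use the zero-temperature Parisi formula.

\section{The variational reduction}\label{sec:variation}

Put $L=4\beta^2$. We use the time $t=\beta^2\xi'(q)=\beta^2(1+q)^2$, whose inverse is
\[
 \phi(t)=\frac{\sqrt t}\beta-1,\qquad \phi'(t)=\frac1{2\beta\sqrt t}=\frac{1+\phi(t)}{2t}.
\]
For a probability measure $\nu$ on $[0,1]$, set $m(t)=\nu([0,\phi(t)])$. Thus $m=0$ on $[0,\beta^2)$; this interval accounts for the one-spin term, which is a Gaussian external field. Let
\begin{equation}\label{eq:pde}
\begin{aligned}
 U_t&=-\tfrac12\bigl(U_{xx}+m(t)U_x^2\bigr),& U(L,x)&=\log\cosh x,\\
 \dd Y_t&=m(t)U_x(t,Y_t)\dd t+\dd W_t,& Y_0&=0.
\end{aligned}
\end{equation}
The Parisi formula \cite{Panchenko} states that $n^{-1}\E\log\sum_\sigma e^{\beta H_n(\sigma)}$ converges to the minimum of
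\begin{equation}\label{eq:functional}
 \mathcal P_\beta(\nu)=\log2+U(0,0)-\frac12\int_{\beta^2}^Lm(t)\phi(t)\dd t.
\end{equation}
The functional is strictly convex for each deterministic field \cite{ACunique}, and hence after averaging over the Gaussian field. So the minimizer $\nu_\beta$ is unique. We write $t_-\le t_+$ for the times of the smallest and largest points of its support.

Write $B=U_x$ and $C=U_{xx}$. With all functions evaluated at $(t,Y_t)$, define
\[
 Q=\E B^2,\quad S=\E C^2,\quad F=\E C_x^2,\quad G=\E C^3,\quad
 J(t;m_0)=\E\bigl[C_{xx}^2-12m_0CC_x^2+6m_0^2C^4\bigr].
\]
We recall the following standard facts from \cite[Lemmas 2.1 and 3.1]{L2}; see also \cite{ACprop}. They hold for every nondecreasing $m$ with values in $[0,1]$.

\begin{enumerate}
\item[(i)] $U$ is even, $0<C\le1-B^2$, $B(t,\pm\infty)=\pm1$, and $C_x\le0$ for $x\ge0$. Each ratio $\partial_x^kC/C$ is bounded. The time derivatives of $\partial_x^kU$ exist almost everywhere and satisfy the differentiated equations.
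\item[(ii)] $\dd B(t,Y_t)=C(t,Y_t)\dd W_t$. The expectation of any polynomial in $B,C,C_x,\dots$ is Lipschitz in $t$, with derivative $M_0+mM_1$ for two expectations $M_0,M_1$ of the same kind. In particular $Q'=S$, and almost everywhere
\begin{equation}\label{eq:ito}
 S'=F-2mG,\qquad F'-2mG'=J(t;m(t)).
\end{equation}
\item[(iii)] If $m_n\to m$ in $L^1$, then the spatial derivatives of $U$ and these expectations converge uniformly.
\end{enumerate}
For $t>0$ the law of $Y_t$ has a positive density, so $F(t)>0$. Setting $m=1$ after $L$ changes $U$ only by a constant. We do this when comparing different values of $\beta$.

\begin{lemma}\label{lem:var}
A measure $\nu$ equals $\nu_\beta$ if and only if the times of its support points minimize $\mathscr V(t)=\int_t^L(Q-\phi)$ over $[\beta^2,L]$. In that case $\beta^2<t_-\le t_+<L$, and
\begin{equation}\label{eq:support}
 Q(t)=\phi(t),\qquad S(t)\le\phi'(t)
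\end{equation}
at the time of every support point. Also $Q\ge\phi$ on $[\beta^2,t_-]$.
\end{lemma}

\begin{proof}
This is the criterion of \cite{WKChen,JT}. The derivative of $U(0,0)$ in a direction $\delta m$ is $\frac12\int Q\,\delta m$; see \cite[Lemma 2.2]{L2}. Hence the derivative of $\mathcal P_\beta$ toward $\widetilde\nu$ is $\frac12\int\mathscr V\dd(\widetilde\nu-\nu)$, with the measures written in the time coordinate. Convexity gives the first claim. Since $Q(\beta^2)>0=\phi(\beta^2)$ and $Q(L)<1=\phi(L)$, the minima are interior, and \eqref{eq:support} follows. Before $t_-$ we have $S'=F>0$, while $\phi'$ decreases. So $S\le\phi'$ there, and $Q-\phi$ decreases to zero at $t_-$.
\end{proof}

Call $(t,m_0)$ \emph{admissible} if $0<t\le L$ and $m(t-)\le m_0\le m(t+)$. Call an admissible pair \emph{critical} if
\begin{equation}\label{eq:critical}
 2tS(t)\ge1+Q(t),\qquad F(t)-2m_0G(t)=-\frac{S(t)}{2t}.
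\end{equation}
Since $F>0$, a critical pair has $m_0>0$, and so $t\ge t_-$. Define
\[
 \mathcal B=\{\beta>0:\ Q=\phi\text{ on }[t_-,t_+]\text{ for the measure }\nu_\beta\}.
\]

\begin{lemma}\label{lem:gap}
If $\beta\notin\mathcal B$, then $\nu_\beta$ has a critical pair with $J(t;m_0)\le3S(t)/(4t^2)$.
\end{lemma}

\begin{proof}
There is a gap $(t',t'')$ of the support on which $Q\not\equiv\phi$. On it, $m$ equals a constant $m_0$. By \eqref{eq:support}, the function $R=S/\phi'=2\beta\sqrt t\,S$ is at most one at both ends, and $\int_{t'}^{t''}(R-1)\phi'=0$. So $R$ has an interior maximum $R(t)>1$. At this point
\begin{equation}\label{eq:atmax}
 1+Q(t)=1+\phi(t')+\int_{t'}^tR\phi'\le R(t)(1+\phi(t))=2tS(t).
\end{equation}
The conditions $R'=0$ and $R''\le0$ read $S'=-S/(2t)$ and $S''\le3S/(4t^2)$. Now use \eqref{eq:ito}.
\end{proof}

The central estimate is the opposite inequality. It is proved in Sections~\ref{sec:pde}--\ref{sec:strict}.

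\begin{theorem}\label{thm:moment}
Let $\beta\in\mathcal B$. Every critical pair of $\nu_\beta$ satisfies $t\le t_+$ and
\[
 J(t;m_0)>\frac{3S(t)}{4t^2}.
\]
\end{theorem}

\section{Estimates for the Parisi PDE}\label{sec:pde}

In Sections~\ref{sec:pde}--\ref{sec:moments}, $m$ is any nondecreasing coefficient with values in $[0,1]$ that vanishes on $[0,t_-)$ for some $t_->0$, and $t\ge t_-$. Put
\[
 \zeta=-\frac{C_x}{2C},\qquad \lambda(t)^2=\zeta_x(t,0),\qquad d=\frac1{\lambda^2t}.
\]
For an admissible pair $(t,m_0)$, define functions of $v=\lambda x$ by
\[
 z=\frac\zeta\lambda,\qquad a=\frac{m_0C}{\lambda^2},\qquad b=\frac{m_0B}\lambda,\qquad
 j=z'-a,\qquad w=z^2,
\]
and set $\mu=a(0)$. Primes on these functions are derivatives in $v$. Thus $z'(0)=1$, $a'=-2az$ and $b'=a$. The next lemma is \cite[Lemmas 3.2--3.4]{L2}, which develop the inequalities of \cite{L1}.

\begin{lemma}\label{lem:shape}
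We have $\lambda>0$ and $0\le\mu\le1$. For $v\ge0$,
\begin{gather*}
 \tanh v\le z\le v,\qquad 0<z'\le1,\qquad z'\ge1-w,\qquad 0\le b\le z,\\
 \mu(1-w)\le a\le\mu z',\qquad j\ge0,\qquad j'\le zj.
\end{gather*}
\end{lemma}

The last inequality controls the growth of $\lambda$.

\begin{lemma}\label{lem:lambda}
For almost every $t$, with $m_0=m(t)$, we have $\frac{\dd}{\dd t}\lambda^2\ge\frac32(1-\mu)\lambda^4$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:pde} gives $\zeta_t=-\frac12\zeta_{xx}-(mB-2\zeta)\zeta_x-2mC\zeta$. One more derivative at $x=0$ gives
\[
 \lambda^{-4}\frac{\dd}{\dd t}\lambda^2=-\frac12z'''(0)+2-3\mu.
\]
Here $z'''(0)=j''(0)-2\mu$, and $j'\le zj$ implies $j''(0)\le j(0)=1-\mu$.
\end{proof}

\section{The diffusion density}

For an admissible pair $(t,m_0)$, write the density of $Y_t$ as $\exp(m_0U(t,x)-V(t,x))$. The inequalities $V_{xxx}\le0$ and $V_{xx}\ge1/t$ are from \cite{L1}. We need the stronger lower bound below, in which
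\begin{equation}\label{eq:r}
 r(t)=\exp\Bigl(-2\int_{t_-}^t\Bigl(\lambda(s)^2+\frac1s\Bigr)\dd s\Bigr).
\end{equation}

\begin{lemma}\label{lem:density}
The function $V(t,\cdot)$ is smooth and even, and $V_x-x/t$ is bounded together with all its spatial derivatives. For $x\ge0$,
\[
 V_x\le\frac xt+m_0B,\qquad V_{xxx}\le0,\qquad V_{xx}\ge\frac1t+r(t)\,m_0C.
\]
\end{lemma}

\begin{proof}
We use three facts from \cite[Lemma 4.1]{L2} and its proof, which rest on a Brownian bridge formula. First, the stated derivative bounds hold, uniformly in the coefficient and in times bounded away from zero. Second, suppose that $m$ is replaced on $[0,t]$ by smooth nondecreasing approximations with terminal value $m_0$. Then $V(t,\cdot)$ converges pointwise, and by the first fact so do its derivatives. Third, for a smooth coefficient,
\[
 V_s=\tfrac12(V_{xx}-V_x^2)+\dot mU.
\]
By (iii), $\lambda$ also converges uniformly. We may therefore assume that $m$ is smooth on $[0,t]$ and $m(t)=m_0$, after decreasing $t_-$ by an arbitrarily small amount.

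Put $\varpi=V_x-x/s$ and $\mathcal L=\partial_s-\frac12\partial_{xx}+V_x\partial_x$. At time $t_-$, both $\varpi$ and $m$ vanish. Direct differentiation gives
\begin{align}
 \mathcal L\varpi&=-\varpi/s+\dot mB,\label{eq:L1}\\
 \mathcal L(mB-\varpi)&=mC(2\zeta-mB+V_x)+\varpi/s,\label{eq:L2}\\
 \mathcal L\varpi_{xx}&=-3V_{xx}\varpi_{xx}+\dot mC_x,\label{eq:L3}\\
 \mathcal L\varpi_x&=-\varpi_x(\varpi_x+2/s)+\dot mC.\label{eq:L4}
\end{align}
The unknowns and zero-order coefficients are bounded on $[t_-,t]\times\mathbb R$, and the drift grows at most linearly. So the maximum principle applies, with barriers $\varepsilon e^{Ks}(1+x^2)$. The unknowns in \eqref{eq:L1}--\eqref{eq:L3} vanish at $x=0$. On the positive half-line, \eqref{eq:L1} gives $\varpi\ge0$. Since $mB\le\zeta$ there, \eqref{eq:L2} gives $\varpi\le mB$. Equation \eqref{eq:L3} gives $\varpi_{xx}\le0$.

For the last inequality, use $C_{xx}=C(4\zeta^2-2\zeta_x)$, $\zeta_x\le\lambda^2$ and $\zeta V_x\ge0$ to get
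\[
 \mathcal LC=C\bigl(2\zeta_x-4\zeta^2+2m\zeta B-mC-2\zeta V_x\bigr)\le C(2\lambda^2-mC).
\]
The function $y=r(s)m(s)C$ satisfies $0\le y\le mC$. By \eqref{eq:r},
\[
 \mathcal Ly\le\dot mC-2(\lambda^2+1/s)y+y(2\lambda^2-mC)\le\dot mC-y(y+2/s).
\]
Comparison with \eqref{eq:L4} on $\mathbb R$ gives $\varpi_x\ge y$.
\end{proof}

\section{Gaussian comparison and the parameter bound}

\begin{proposition}\label{prop:d}
If $2tS(t)\ge1+Q(t)$, then $d<2/3$.
\end{proposition}

\begin{proof}
Put $\theta=1/d$, $I(v)=B(t,v/\lambda)$ and $c=I'$. Then $\int_0^\infty c=1$ and $c'=-2zc$. The first inequality of Lemma~\ref{lem:density} says that the ratio of the density of $Y_t$ to that of $\sqrt tZ$ increases in $|x|$. Therefore
\[
 tS\le\theta\,\E c(\sqrt\theta Z)^2,\qquad 1-Q\le1-\E I(\sqrt\theta Z)^2.
\]

We compare $c$ with $c_G(v)=2\pi^{-1/2}e^{-v^2}$ and its odd primitive $I_G$. Define $\chi,\chi_G$ on $(-1,1)$ by $\chi\circ I=c$ and $\chi_G\circ I_G=c_G$. Both tend to zero at $\pm1$, and
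\[
 \chi\chi''=-2z'\ge-2=\chi_G\chi_G''.
\]
At a positive maximum of $\chi-\chi_G$ this would give $\chi''>\chi_G''$. Hence $\chi\le\chi_G$, and so $I^{-1}\ge I_G^{-1}$ on $[0,1)$. For a nonnegative decreasing function $g$,
\[
 \int_0^\infty c^2g=\int_0^1\chi\cdot(g\circ I^{-1})\le\int_0^1\chi_G\cdot(g\circ I_G^{-1})=\int_0^\infty c_G^2g.
\]
Taking $g$ to be the density of $|\sqrt\theta Z|$ gives $tS\le4\theta/(\pi\sqrt{1+4\theta})$.

Next, $z\ge\tanh v$ makes $c/\sech^2v$ nonincreasing, so $I\ge\tanh v$ for $v\ge0$. The function $2\log\cosh v-\pi v^2/4$ is concave in $v^2$, first positive and then negative. So the probability densities $e^{-\pi v^2/4}$ and $\sech^2v$ on $[0,\infty)$ cross once, and the first is larger near zero. Thus
\[
 1-Q\le\E\sech^2(\sqrt\theta Z)\le\E e^{-\pi\theta Z^2/4}=(1+\pi\theta/2)^{-1/2}.
\]
The hypothesis now gives
\[
 2\le h(\theta):=\frac{8\theta}{\pi\sqrt{1+4\theta}}+\frac1{\sqrt{1+\pi\theta/2}}.
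\]
Since $(1+4\theta)/(1+\pi\theta/2)$ is at most $8/\pi$ and at most $2(1+2\theta)$,
\[
 (1+4\theta)^{3/2}h'(\theta)=\frac8\pi(1+2\theta)-\frac\pi4\Bigl(\frac{1+4\theta}{1+\pi\theta/2}\Bigr)^{3/2}
 \ge\Bigl(\frac8\pi-\sqrt{2\pi}\Bigr)(1+2\theta)>0.
\]
Finally $h(3/2)<1.444+0.546<2$, so $\theta>3/2$.
\end{proof}

\section{Moment inequalities under the weighted law}\label{sec:moments}

Fix an admissible pair. As in \cite{L1,L2}, let $\av\cdot$ be expectation for the law of $\lambda|Y_t|$ reweighted by $C(t,Y_t)^2/S(t)$. Write $[g,h]$ for the covariance under this law, and put $\bar w=\av w$, $\bar j=\av j$, $\bar a=\av a$. Regard $V$ as a function of $v$, and set
\[
 N=V'+z-b,\qquad \Theta=N+3z,\qquad \Phi=2w-a.
\]
The weighted density has logarithmic derivative $-\Theta$ and Gaussian decay. So for odd smooth $\varphi$ whose derivatives have polynomial growth,
\begin{equation}\label{eq:ibp}
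 \av{\varphi'}=\av{\varphi\Theta}.
\end{equation}
Taking $\varphi=z$ gives
\begin{equation}\label{eq:meanj}
 \bar j=\av{zN}+\bar w+\av\Phi.
\end{equation}
Taking $\varphi=zg$ with $g$ even gives
\begin{equation}\label{eq:Y}
 [\mathcal Y,g]=\av{zg'},\qquad\text{where }\mathcal Y=z\Theta-z'.
\end{equation}
Differentiating $C$ twice shows that
\begin{equation}\label{eq:scaling}
 F-2m_0G=2\lambda^2S\av\Phi,\qquad J=2\lambda^4S\,\av{2(z'-2w)^2-24aw+3a^2}.
\end{equation}

Let $\gamma$ be any number with
\begin{equation}\label{eq:gamma}
 0<\gamma\le d+1-(1-r(t))\mu.
\end{equation}
Lemmas~\ref{lem:shape} and~\ref{lem:density} give $N'=V''+j\ge d+z'-(1-r(t))a$. Hence, for $v\ge0$,
\begin{equation}\label{eq:N}
 N'\ge\gamma z',\qquad \gamma z\le N\le dv+z.
\end{equation}

\subsection{The covariance identity}

We work with four functions:
\[
 \sP=w+a,\qquad \sA=-a,\qquad \sH=w+a-2j,\qquad \sZ=zN.
\]
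They are nondecreasing on $[0,\infty)$, because $\sP'=2zj$, $\sA'=2za$ and $\sH'=2(zj-j')$. We have
\begin{equation}\label{eq:basis}
 w=\sP+\sA,\qquad 2j=\sP-\sH,\qquad \Phi=2\sP+3\sA,\qquad
 \mathcal Y=\sZ+\tfrac52\sP+4\sA+\tfrac12\sH.
\end{equation}
Put $K=N^2-V''+\sP$ and
\[
 \mathcal G=\tfrac12[\Phi,K]+[\sH,\mathcal Y-\Phi].
\]
The following is the covariance identity of \cite{L1}. We verify it at a fixed time, so that it applies to every admissible pair.

\begin{lemma}\label{lem:identity}
We have $J/(2\lambda^4S)=2\av\Phi^2+\bar j\av\Phi+\mathcal G$.
\end{lemma}

\begin{proof}
With $\varphi=\Theta-6z$, we have $K=\varphi\Theta-\varphi'+10w-2z'$. Applying \eqref{eq:ibp} to $\varphi$, $\Phi\varphi$ and $\Phi'$ gives
\[
 [\Phi,K]=\av{\Phi''-6z\Phi'}+[\Phi,10w-2z'].
\]
By \eqref{eq:Y} and $5w-z'-\sH=2\Phi+j$,
\[
 \mathcal G+2\av\Phi^2+\bar j\av\Phi=\av{\tfrac12\Phi''-3z\Phi'+z\sH'+\Phi(2\Phi+j)}.
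\]
Here $\Phi'=z(4j+6a)$ and $\frac12\Phi''+z\sH'=(a+j)(2j+3a)-6aw+2wj$. So the integrand is
\[
 2j^2+4aj+5a^2-32aw-8wj+8w^2,
\]
which equals the integrand of $J$ in \eqref{eq:scaling}.
\end{proof}

\subsection{A lower bound by first moments}

\begin{proposition}\label{prop:G}
For $\gamma$ as in \eqref{eq:gamma}, we have $\mathcal G\ge\bar w(\kappa_0\bar j+\kappa_1\bar a)$, where
\[
 (\kappa_0,\kappa_1)=(2\gamma,0)\quad\text{if }\gamma\le\tfrac12,\qquad
 (\kappa_0,\kappa_1)=\Bigl(\gamma+\frac12,\ \frac\gamma2-\frac16\Bigr)\quad\text{if }\gamma>\tfrac12.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Y} and \eqref{eq:basis},
\[
 [\mathcal Y,\sP]=2\av{wj}=2\bar w\bar j+[w,\sP-\sH],\qquad
 [\mathcal Y,\sA]=2\av{wa}=2\bar w\bar a-2[w,\sA].
\]
Thus both products of means are sums of covariances:
\begin{align*}
 2\bar w\bar j&=[\sZ+\tfrac32\sP+3\sA,\sP]+[\sH,\tfrac32\sP+\sA],\\
 2\bar w\bar a&=[\sZ+\tfrac92\sP+6\sA+\tfrac12\sH,\sA].
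\end{align*}
Two nondecreasing functions have nonnegative covariance. By Lemma~\ref{lem:density} and \eqref{eq:N}, the functions $-V''$, $N^2-\gamma\sZ$ and $\sZ-\gamma w$ are nondecreasing. The first two give
\[
 2\mathcal G\ge[2\sP+3\sA,\gamma\sZ+\sP]+[\sH,2\sZ+\sP+2\sA].
\]
Subtract $2\bar w(\kappa_0\bar j+\kappa_1\bar a)$. The terms containing $\sZ$ add up to
\[
 [(2\gamma-\kappa_0)\sP+(3\gamma-\kappa_1)\sA+2\sH,\ \sZ].
\]
The first argument is nondecreasing, so replacing $\sZ$ by $\gamma(\sP+\sA)$ can only decrease this. What remains is a combination of five nonnegative covariances, with the following coefficients.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
 &\text{coefficient}&\gamma\le\frac12&\gamma>\frac12\\\hline
 {[\sP,\sP]}&\gamma(2\gamma-\kappa_0)+2-\frac32\kappa_0&2-3\gamma&\gamma^2-2\gamma+\frac54\\
 {[\sP,\sA]}&\gamma(5\gamma-\kappa_0-\kappa_1)+3-3\kappa_0-\frac92\kappa_1&3(1-\gamma)^2&\frac72\gamma^2-\frac{67}{12}\gamma+\frac94\\
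 {[\sA,\sA]}&\gamma(3\gamma-\kappa_1)-6\kappa_1&3\gamma^2&\frac52\gamma^2-\frac{17}6\gamma+1\\
 {[\sH,\sP]}&2\gamma+1-\frac32\kappa_0&1-\gamma&\frac12\gamma+\frac14\\
 {[\sH,\sA]}&2\gamma+2-\kappa_0-\frac12\kappa_1&2&\frac34\gamma+\frac{19}{12}
\end{array}
\]
The three quadratics in the last column have discriminants $-1$, $-47/144$ and $-71/36$. So every coefficient is positive.
\end{proof}

\subsection{Bounds at a critical pair}

Put $\delta=d/4$. At a critical pair, \eqref{eq:scaling} and Proposition~\ref{prop:d} give
\begin{equation}\label{eq:delta}
 \av\Phi=-\delta,\qquad \bar a=2\bar w+\delta,\qquad \delta<\tfrac16.
\end{equation}

\begin{lemma}\label{lem:means}
At a critical pair, $\mu<4/5$. Moreover, for $\gamma$ as in \eqref{eq:gamma},
\begin{equation}\label{eq:means}
 \bar j\ge\max\{(1+\gamma)\bar w,\ 1-3\bar w\}-\delta,\qquad
 5\bar w\ge1-\frac d{3+\gamma}.
\end{equation}
\end{lemma}

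\begin{proof}
The two bounds on $\bar j$ follow from \eqref{eq:meanj} with $N\ge\gamma z$, and from $j\ge1-w-a$. Taking $\varphi=v$ in \eqref{eq:ibp} gives $\av{vz}\le1/(3+\gamma)$. In particular $\bar w\le1/3$. By \eqref{eq:N},
\[
 1-\bar w\le\av{z'}=\av{z\Theta}\le d\av{vz}+4\bar w,
\]
which gives the lower bound on $\bar w$.

Since $\sH\ge\sH(0)=3\mu-2$, we have $\bar j\le1-\frac32\mu+\frac32\bar w+\frac12\delta$. Compare this with the first lower bound on $\bar j$ for $\gamma=d+1-\mu$:
\begin{equation}\label{eq:mu}
 \tfrac32\mu-1\le\tfrac32\delta+(\mu-\tfrac12-4\delta)\bar w.
\end{equation}
Suppose that $\mu\ge4/5$. Averaging $a\ge\mu(1-w)$ gives $\bar w\ge(\mu-\delta)/(2+\mu)>1/5$. The right side of \eqref{eq:mu} is affine in $\bar w$, so \eqref{eq:mu} also holds with $\bar w$ replaced by $1/3$ or by $1/5$. These give $\mu\le(5+\delta)/7$ and $\mu\le(9+7\delta)/13$ respectively. Both bounds are below $4/5$, a contradiction.
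\end{proof}

\section{The strict inequality}\label{sec:strict}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $\beta\in\mathcal B$, and let $(t,m_0)$ be critical. After $t_+$ we have $m=1$ and $B=\tanh x$, so $\mu=1$. Lemma~\ref{lem:means} therefore gives $t\le t_+$.

\medskip
\emph{Step 1: The choice of $\gamma$.}
We claim that \eqref{eq:gamma} holds for
\begin{equation}\label{eq:choice}
 \gamma=d+\frac15\quad\text{if }d<\frac25,\qquad
 \gamma=d+\frac15+\frac45\Bigl(\frac{3d}2\Bigr)^4\quad\text{if }d\ge\frac25.
\end{equation}
Since $\mu<4/5$, it suffices to show that $r(t)\ge(3d/2)^4$ when $d\ge2/5$. This is clear if $t=t_-$, because then $r=1$ and $d<2/3$.

Suppose that $t>t_-$, and put $\theta(s)=s\lambda(s)^2$. On $[t_-,t_+]$ we have $Q=\phi$ and $S=\phi'$. Hence $2sS=1+Q$ and $S'=-S/(2s)$. So $\theta(t_-)>3/2$ by Proposition~\ref{prop:d}, and $(s,m(s))$ is critical for almost every $s\in(t_-,t)$. Lemmas~\ref{lem:lambda} and~\ref{lem:means} give
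\[
 (\log\theta)'\ge\frac1s+\frac3{10}\lambda^2.
\]
In particular $\theta(s)\le\theta(t)\le5/2$, and therefore
\[
 2\Bigl(\lambda^2+\frac1s\Bigr)\le4\Bigl(\frac1s+\frac3{10}\lambda^2\Bigr)\le4(\log\theta)'.
\]
Integrating gives $r(t)\ge(\theta(t_-)/\theta(t))^4\ge(3d/2)^4$, as claimed.

The choice \eqref{eq:choice} satisfies $\gamma\le5/3$. It also satisfies $6d\le3+\gamma$: this follows from $\gamma\ge d+1/5$ if $d\le0.64$, and from $\gamma>1$ otherwise. Hence \eqref{eq:means} gives $\bar w\ge1/6$.

By Lemma~\ref{lem:identity} and \eqref{eq:delta}, the desired inequality is $2\delta^2-\delta\bar j+\mathcal G>6\delta^2$. By Proposition~\ref{prop:G}, it is enough to show that $E(\bar w,\bar j)>0$, where
\[
 E(x,y)=x\bigl(\kappa_0y+\kappa_1(2x+\delta)\bigr)-\delta y-4\delta^2.
\]

\medskip
\emph{Step 2: The range $d\le3/10$.}
Here $\gamma\le1/2$. By \eqref{eq:means},
\[
 \bar j\ge\frac{1+\gamma}{4+\gamma}-\frac d4\ge\frac14.
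\]
The second inequality holds because the middle expression is concave in $d$ and exceeds $1/4$ at $d=0$ and $d=3/10$. Thus $4\delta^2\le d^2\bar j$, and
\[
 E(\bar w,\bar j)\ge\Bigl(\frac\gamma3-\frac d4-d^2\Bigr)\bar j=\Bigl(\frac1{15}+\frac d{12}-d^2\Bigr)\bar j>0.
\]

\medskip
\emph{Step 3: The range $3/10<d<2/3$.}
Now $\gamma>1/2$. For $x\ge1/6$ and $y\ge0$, the function $E$ increases in both variables, since $\kappa_0/6>\delta$. Put $x=\min\{\bar w,1/(4+\gamma)\}\ge1/6$. By \eqref{eq:means}, $\bar j\ge1-3x-\delta>0$. So $E(\bar w,\bar j)\ge E(x,1-3x-\delta)$, and this equals
\[
 E\bigl(\tfrac16,\tfrac12-\delta\bigr)+\bigl(x-\tfrac16\bigr)
 \Bigl\{\kappa_1\bigl(2x+\tfrac13\bigr)+(3-\kappa_0+\kappa_1)\delta-\kappa_0\bigl(3x-\tfrac12\bigr)\Bigr\}.
\]
The expression in braces is positive. Indeed,
\[
 \kappa_0\bigl(3x-\tfrac12\bigr)\le\frac{(\gamma+\frac12)(2-\gamma)}{2(4+\gamma)}\le\frac{25}{144}<\frac15,
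\]
while the first two terms add up to at least
\[
 \frac\gamma3-\frac19+\Bigl(\frac73-\frac\gamma2\Bigr)\delta\ge\frac1{18}+\frac{25}{12}\cdot\frac3{40}>\frac15.
\]
It remains to check the sign of
\[
 6E\bigl(\tfrac16,\tfrac12-\delta\bigr)=\gamma\Bigl(\frac23-\frac d8\Bigr)+\frac7{36}-\frac{11}{12}d-\frac98d^2.
\]
For $d<2/5$ this equals
\[
 \frac{59}{180}-\frac{11}{40}d-\frac54d^2\ge\frac4{225}.
\]
For $d\ge2/5$, the extra term in \eqref{eq:choice} adds at least $\frac{189}{80}d^4$ to the same polynomial. Using $d\le d^2+1/4$, we obtain the lower bound
\[
 \frac{373}{1440}-\frac{61}{40}d^2+\frac{189}{80}d^4.
\]
This is positive, because $(61/40)^2<2.33$ and $4\cdot\frac{373}{1440}\cdot\frac{189}{80}>2.44$.
\end{proof}

\section{Structure of the Parisi measure}\label{sec:structure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Every $\beta$ belongs to $\mathcal B$.}
If $\beta<1/2$, then $S\le1<\phi'$ on $[\beta^2,L]$. So $Q-\phi$ has at most one zero, and $\beta\in\mathcal B$.

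Let $\beta_n\to\beta>0$. The functional \eqref{eq:functional} is jointly continuous and has a unique minimizer, so $\nu_{\beta_n}\to\nu_\beta$ weakly. Thus the coefficients $m_n$ converge at continuity points of $m$ and in $L^1$. By (iii), all the moments converge uniformly.

Suppose that every $\beta_n$ is in $\mathcal B$. Each $t\in(t_-,t_+)$ eventually lies between the extreme support times of $\nu_{\beta_n}$, so $Q(t)=\phi(t)$. Hence $\mathcal B$ is closed in $(0,\infty)$.

Suppose instead that no $\beta_n$ is in $\mathcal B$. Lemma~\ref{lem:gap} gives critical pairs with times in $[\beta_n^2,4\beta_n^2]$, and a subsequence of them converges. The limit is admissible for $m$, since the functions $m_n$ are monotone. By uniform convergence, it is critical and satisfies $J\le3S/(4t^2)$. Theorem~\ref{thm:moment} shows that $\beta\notin\mathcal B$. Hence $\mathcal B$ is also open, and $\mathcal B=(0,\infty)$.

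\medskip
\emph{Step 2: Density and atoms.}
Assume that $t_-<t_+$. Since $S=\phi'$ on $[t_-,t_+]$, equation \eqref{eq:ito} and right-continuity give
\begin{equation}\label{eq:m}
 m=\frac{F+S/(2t)}{2G}\qquad\text{on }[t_-,t_+).
\end{equation}
The right side is Lipschitz and positive on the closed interval. In this step we let $m$ denote it there. If $m$ and all polynomial moments are $C^k$, then the moments are $C^{k+1}$ by (ii), and so is $m$ by \eqref{eq:m}. Thus $m$ is smooth up to both endpoints. This is the bootstrap of \cite{ACprop,L2}.

Every pair $(t,m(t))$ with $t\in[t_-,t_+]$ is critical. Differentiating $S'=F-2mG$ and applying Theorem~\ref{thm:moment} gives
\[
 2Gm'=J(t;m(t))-\frac{3S}{4t^2}>0.
\]
So the support is the whole interval, and the density is smooth and positive. The lower atom has mass $m(t_-)>0$. At $t_+$ we have $B=\tanh x$, so $\mu=m(t_+-)$. Lemma~\ref{lem:means} bounds the upper atom below by $1/5$.

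\medskip
\emph{Step 3: The replica-symmetric region.}
For $\nu=\delta_q$ and $t_-=\beta^2(1+q)^2$, the conditions \eqref{eq:AT} are \eqref{eq:support} at $t_-$. They are therefore necessary, and they fail for all $q\in[0,1]$ when $\beta$ is large.

Conversely, assume \eqref{eq:AT}. As in Lemma~\ref{lem:var}, $Q\ge\phi$ before $t_-$. Suppose that the maximum of $R=S/\phi'$ on $[t_-,L]$ exceeds one, and let it be attained at $t>t_-$. Then \eqref{eq:atmax} holds with $t'=t_-$, so $d<2/3$. Also $R'(t-)\ge0$, which gives $\av\Phi\ge-d/4>-1/6$ for $m_0=1$. At this time $a=1-w$ and $j=0$, so $\av\Phi=3\bar w-1$ and $\bar w>5/18$. Now \eqref{eq:meanj} gives $0\ge\bar w+\av\Phi>0$, a contradiction. Hence $R\le1$ and $Q\le\phi$ after $t_-$. So $t_-$ minimizes $\mathscr V$, and $\nu_\beta=\delta_q$ by Lemma~\ref{lem:var}.
\end{proof}

\section{The local algorithm}\label{sec:alg}

The construction adapts the incremental message passing of \cite{Montanari,AMS,Sellke,AMScut,CHM}. We give a direct analysis for 3-SAT, including the one-spin term.

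\subsection{The energy of the martingale}

\begin{lemma}\label{lem:energy}
For the measure $\nu_\beta$, we have $\int_0^{t_+}\E C(t,Y_t)\dd t\ge\beta P_*-3$.
\end{lemma}

\begin{proof}
It\^o's formula gives
\[
 U(0,0)=\E\log\cosh Y_L-\frac12\int_0^LmQ,\qquad
 \E[Y_L\tanh Y_L]=\int_0^L(\E C+mQ).
\]
Since $\log\cosh y\le y\tanh y$, the Parisi formula implies
\[
 \beta P_*\le\mathcal P_\beta(\nu_\beta)\le\log2+\int_0^L\E C+\frac12\int_{\beta^2}^Lm(Q-\phi).
\]
By Theorem~\ref{thm:main}, the last integral equals $\mathscr V(t_+)$, which is at most $\mathscr V(L)=0$. For $t\ge t_+$ we have $\E C=1-Q\le1-q_+$. Also $L-t_+\le4\beta^2(1-q_+)$ and
\[
 (1-q_+)^2=\bigl(\E C(t_+,Y_{t_+})\bigr)^2\le S(t_+)\le\phi'(t_+)\le\frac1{2\beta^2}.
\]
Thus $\int_{t_+}^L\E C\le2$, and the claim follows.
\end{proof}

Rescale time by setting
\[
 T=\frac{t_+}{\beta^2}\in(1,4),\qquad \widetilde W_s=\frac{W_{\beta^2s}}\beta,\qquad
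 M_s=B(\beta^2s,Y_{\beta^2s}),\qquad q(s)=\E M_s^2.
\]
Then $M$ is a martingale bounded by one, and $\E[M_s\widetilde W_{s'}]=\int_0^{\min(s,s')}e$, where $e(s)=\beta\,\E C(\beta^2s,Y_{\beta^2s})>0$. Theorem~\ref{thm:main} and Lemmas~\ref{lem:var} and~\ref{lem:energy} give
\begin{equation}\label{eq:feasible}
 1+q(s)\ge\sqrt s\quad(1\le s\le T),\qquad 1+q(T)=\sqrt T,\qquad \int_0^Te\ge P_*-\frac3\beta.
\end{equation}

\subsection{Construction}

Fix $\tau>1$. Put $s_0=1$ and $s_{\ell+1}=(1+\tau^2q(s_\ell))^2$ as long as $s_\ell\le T$. By \eqref{eq:feasible},
\[
 \sqrt{s_{\ell+1}}-\sqrt{s_\ell}\ge(\tau^2-1)q(1)>0.
\]
So there is a last index $k$ with $s_k\le T$. This is the step that would fail in a gap. Since $s_{k+1}>T$, we have $q(T)-q(s_k)\le\tau^2-1$. Hence
\begin{equation}\label{eq:end}
 \int_{s_k}^Te=\E[(M_T-M_{s_k})\widetilde W_T]\le2\sqrt{\tau^2-1}.
\end{equation}

Let $\omega$ be a Brownian path on $[0,4]$, and let $y^0,\dots,y^\ell$ be real numbers. Add to $\omega$ the piecewise linear function, vanishing at zero, that makes its values at $s_0,\dots,s_\ell$ equal to $y^0,\dots,y^\ell$. Use the result as $\widetilde W$ in \eqref{eq:pde}, and call the resulting value of $M_{s_\ell}$
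\[
 f_\ell(y^0,\dots,y^\ell;\omega).
\]
The drift in \eqref{eq:pde} has bounded spatial derivatives. So $|f_\ell|\le1$, and the first two derivatives of $f_\ell$ in $y$ are bounded uniformly in $(y,\omega)$. If $y$ is independent of $\omega$ and has the law of $(\widetilde W_{s_0},\dots,\widetilde W_{s_\ell})$, the modified path is Brownian. In that case $(y,f_0,\dots,f_\ell)$ has the joint law of the corresponding values of $\widetilde W$ and $M$.

Give each variable $i$ an independent path $\omega_i$. For a clause $c$, let $\eta_{ci}\in\{-1,1\}$ be the sign of the literal of $i$. The indicator that $c$ is satisfied is $\frac78+\frac18h_c(\sigma)$, where
\[
 h_c(x)=1-\prod_{i\in c}(1-\eta_{ci}x_i).
\]
Start from $x^0_{i\to c}=0$, and for $0\le\ell\le k$ set
\begin{gather*}
 u^\ell_{c\to i}=\eta_{ci}\prod_{i'\in c\setminus i}(1-\eta_{ci'}x^\ell_{i'\to c}),\qquad
 y^\ell_i=\frac1{\sqrt{3\alpha}}\sum_{c\ni i}u^\ell_{c\to i},\qquad
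 y^\ell_{i\to c}=y^\ell_i-\frac{u^\ell_{c\to i}}{\sqrt{3\alpha}},\\
 x^{\ell+1}_{i\to c}=\tau f_\ell(y^0_{i\to c},\dots,y^\ell_{i\to c};\omega_i).
\end{gather*}
Finally put $x_i=f_k(y_i^0,\dots,y_i^k;\omega_i)\in[-1,1]$, and draw the signs $\widehat\sigma_i$ independently with means $x_i$. The few clauses with a repeated variable are ignored. The radius and the cost are as stated in Theorem~\ref{thm:alg}.

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Fix $\beta$, $\tau$ and $\alpha$. As $n\to\infty$, the neighborhoods of two uniformly chosen clauses converge to independent trees, in which each variable lies in $\mathrm{Poisson}(3\alpha)$ further clauses. Since $h_c$ is multilinear, the second moment method gives
\begin{equation}\label{eq:local}
 \frac1n\SAT(\widehat\sigma)\longrightarrow\frac{7\alpha}8+\frac\alpha8\,\E h_c(x)
\end{equation}
in probability, where $c$ is the root clause of the tree. We now let $\alpha\to\infty$.

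\medskip
\emph{Step 1: The law of the messages.}
The data $(y_{i\to c},\omega_i)$ of the three variables of $c$ are independent and identically distributed, and are independent of the signs $\eta_{ci}$. Averaging over the signs gives
\[
 \E u^\ell=0,\qquad \E[u^\ell u^{\ell'}]=\bigl(1+\E[x^\ell x^{\ell'}]\bigr)^2.
\]
The vector $y_{i\to c}$ is independent of $\omega_i$. It is a normalized Poisson sum of bounded independent copies of $u$. We claim that
\begin{equation}\label{eq:clt}
 (y^0_{i\to c},\dots,y^\ell_{i\to c})\Longrightarrow(\widetilde W_{s_0},\dots,\widetilde W_{s_\ell}).
\end{equation}
Since $x^0=0$, we have $\E[u^0u^{\ell'}]=1=s_0$ for every $\ell'$. In particular \eqref{eq:clt} holds for $\ell=0$. If it holds for $\ell$, then for $\ell_1\le\ell_2\le\ell$ the martingale property gives $\E[x^{\ell_1+1}x^{\ell_2+1}]\to\tau^2q(s_{\ell_1})$. Hence $\E[u^{\ell_1+1}u^{\ell_2+1}]\to s_{\ell_1+1}$. The central limit theorem gives \eqref{eq:clt} for $\ell+1$.

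\medskip
\emph{Step 2: The value of a clause.}
Put $\widehat x_i=f_k(y_{i\to c};\omega_i)$. Taylor's formula, with a uniform error, gives
\[
 h_c(x)=h_c(\widehat x)+\frac1{\sqrt{3\alpha}}\sum_{i\in c}\sum_{\ell=0}^k
 \partial_ih_c(\widehat x)\,u^\ell_{c\to i}\,\partial_\ell f_k(y_{i\to c};\omega_i)+O(\alpha^{-1}).
\]
The first term has mean zero. The product $\partial_ih_c(\widehat x)u^\ell_{c\to i}$ depends only on the other two variables and their signs, and its mean is $(1+\E[\widehat x\,x^\ell])^2$. By \eqref{eq:clt}, this mean converges to $\widetilde s_\ell$, where
\[
 \widetilde s_0=1,\qquad \widetilde s_\ell=(1+\tau q(s_{\ell-1}))^2\quad(\ell\ge1).
\]
Let $\pi_\ell$ be the mean of $\partial_\ell f_k$ under the Gaussian law in \eqref{eq:clt}. Then
\begin{equation}\label{eq:value}
 \alpha\,\E h_c(x)=\sqrt{3\alpha}\,(\mathcal E+o(1)),\qquad \mathcal E=\sum_{\ell=0}^k\pi_\ell\widetilde s_\ell.
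\end{equation}

Set $s_{-1}=\widetilde s_{-1}=0$. Gaussian integration by parts gives
\[
 (s_\ell-s_{\ell-1})\sum_{\ell'\ge\ell}\pi_{\ell'}
 =\E\bigl[M_{s_k}(\widetilde W_{s_\ell}-\widetilde W_{s_{\ell-1}})\bigr]=\int_{s_{\ell-1}}^{s_\ell}e>0.
\]
For $q\ge0$, the derivative of $(1+\tau q)^2$ is at least $\tau^{-2}$ times that of $(1+\tau^2q)^2$. So $\widetilde s_\ell-\widetilde s_{\ell-1}\ge\tau^{-2}(s_\ell-s_{\ell-1})$. Summation by parts, \eqref{eq:feasible} and \eqref{eq:end} now give
\[
 \mathcal E\ge\tau^{-2}\int_0^{s_k}e\ge\tau^{-2}\Bigl(P_*-\frac3\beta-2\sqrt{\tau^2-1}\Bigr).
\]

\medskip
\emph{Step 3: Conclusion.}
Choose $\beta$ large and $\tau$ close to one, so that $\mathcal E\ge P_*-\varepsilon$. Changing one clause changes $\max\SAT$ by at most one, so $n^{-1}\max\SAT$ concentrates around its mean. For large $\alpha$, the theorem follows from \eqref{eq:opt}, \eqref{eq:local} and \eqref{eq:value}.
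\end{proof}

\begin{remark}
Exact real arithmetic is not needed. Each $f_\ell$ is Lipschitz in $y$ and continuous in $\omega$, so it is a pointwise limit of finite lookup tables, locally uniformly in $y$. For fixed $\alpha$, bounded convergence shows that such tables, with finitely many random bits per variable, change the limit in \eqref{eq:local} by an arbitrarily small amount.
\end{remark}

\end{document}
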